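\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\newcommand{\RANK}{\texttt{rank}}
\newcommand{\SELECT}{\texttt{select}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\DeclareMathOperator{\polylog}{polylog}

\title{Dense Dynamic Fully Indexable Dictionaries:\\
Optimal Time with Polynomially Small Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic fully indexable dictionary (FID) maintains a bit-vector of length $u$
with $n$ ones under bit updates, and answers \RANK{} and \SELECT{} queries.
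The optimal time per operation is $\Theta(\log u/\log\log u)$.
For bit-vectors of constant density, the best published FID with this running time uses
$u/2^{(\log u)^{1/3-o(1)}}$ bits beyond the minimum $\lg\binom un$
[Kuszmaul, Liang and Zhou, SODA 2026].
For polynomially sparse bit-vectors, a lower bound shows that this running time forces
$n^{1-o(1)}$ extra bits [Li, Liang, Yu and Zhou, FOCS 2023].

We show that dense bit-vectors have no such barrier.
When $n/u$ is bounded away from $0$ and $1$, we give a Word-RAM FID that uses
\[
\lg\binom un+\O(u^{1-c})\text{ bits},
\]
for an absolute constant $c>0$, and takes $\O(\log u/\log\log u)$ time per operation.
The same structure stores a bit-vector of any density in $u+\O(u^{1-c})$ bits.
In the cell-probe model, where lookup tables and random bits are free,
the extra term drops to $\polylog u$ with the same running time.
The structure is always correct. Its time bounds hold in expectation,
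and are amortized for updates.
\end{abstract}

\section{Introduction}

We work in the Word-RAM model with words of $w=\Theta(\log u)$ bits.
A \emph{fully indexable dictionary} (FID)~\cite{RRR07} represents a bit-vector
$B\in\{0,1\}^u$ and answers the following queries:
\begin{enumerate}
\item $\RANK(x)$, the number of ones among $B[0],\dots,B[x]$, and
\item $\SELECT_1(r)$ and $\SELECT_0(r)$, the positions of the $r$-th one and of the $r$-th zero.
\end{enumerate}
The FID is \emph{dynamic} if single bits of $B$ can be overwritten.
Let $n$ be the current number of ones.
A FID that occupies $\lg\binom un+R$ bits has \emph{redundancy} $R$.

The running time of this problem is understood.
Fredman and Saks~\cite{FS89} showed that some operation takes $\Omega(\log u/\log\log u)$ time,
even with randomization, amortization and unlimited space.
By padding, their bound holds at every constant density.
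The question is how little redundancy is compatible with this time.

For dense bit-vectors, the first solutions saved at most a logarithmic factor over $u$~\cite{RRR01,NS14}.
Li, Liang, Yu and Zhou~\cite{LLYZ23a} dynamized the spill-over trees of P\u{a}tra\c{s}cu~\cite{Pat08}
and reached $u/2^{(\log u)^{1/5-o(1)}}$.
Kuszmaul, Liang and Zhou~\cite{KLZ26} raised the exponent $1/5$ to $1/3$,
with expected amortized time, and also handled sparse sets.
Domingues~\cite{Dom26a,Dom26b} gave deterministic worst-case FIDs for all densities and word sizes,
with redundancy $\O(nw^{\eps})$ and later $\O(n)$.
At constant density, all of these bounds are at least $u^{1-o(1)}$; see Table~\ref{tbl}.

For sparse sets, a polynomial saving is impossible.
If $u=n^{1+\Theta(1)}$, a dynamic dictionary with operation time $t$ needs redundancy
$n/2^{\O(t)}$~\cite{LLYZ23b}
(see~\cite{DAm26} for a repair of one step of the proof and an extension to larger universes).
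At the optimal time, this is $n^{1-o(1)}$.
The static problem behaves differently.
Yu~\cite{Yu19} supports \RANK{} in $\O(t)$ time with
$u+u/(\log u)^{\Omega(t)}+u^{1-c}$ bits.
The last term pays for a lookup table, and without it the bound is tight~\cite{PV10}.
Thus $\O(\log u/\log\log u)$ time buys a polynomial saving for static bit-vectors.
We prove that it does so for dynamic ones as well,
with \SELECT, and relative to $\lg\binom un$.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}\hline
Reference & Model & Randomized & Redundancy\\\hline
\cite{Dom26a} & Word-RAM & no & $\O(uw^{\eps})$\\\hline
\cite{Dom26b} & Word-RAM & no & $\O(u)$\\\hline
\cite{NS14} & Word-RAM & no & $\O(u\log\log u/\log u)$\\\hline
\cite{LLYZ23a} & Word-RAM & no & $u/2^{(\log u)^{1/5-o(1)}}$\\\hline
\cite{KLZ26} & Word-RAM & yes & $u/2^{(\log u)^{1/3-o(1)}}$\\\hline
Theorem~\ref{thm:ram} & Word-RAM & yes & $\O(u^{1-c})$\\\hline
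Theorem~\ref{thm:probe} & Cell-probe & yes & $\polylog u$\\\hline
\end{tabular}
\caption{Dynamic FIDs with $\O(\log u/\log\log u)$ time per operation,
evaluated at constant density.}
\label{tbl}
\end{table}

\subsection{Contributions}

Our structures never err, and their space bounds hold for every outcome of the random choices.
The time bounds assume that the sequence of operations does not depend on these choices.

\begin{theorem}[Dense dynamic FID]\label{thm:ram}
There is an absolute constant $c>0$ such that, for every constant $0<\gamma<1/2$,
there is a dynamic FID in the Word-RAM model with the following properties.
Queries take $\O(\log u/\log\log u)$ expected time,
and updates take $\O(\log u/\log\log u)$ expected amortized time.
The space is always at most $u+\O(u^{1-c})$ bits, and it is
\[
\lg\binom un+\O(u^{1-c})\text{ bits}\qquad\text{whenever }\gamma u\le n\le(1-\gamma)u .
\]
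These bounds include lookup tables, random bits and working memory.
\end{theorem}

\begin{theorem}[Cell-probe FID]\label{thm:probe}
In the cell-probe model with public random bits,
Theorem~\ref{thm:ram} holds with $\polylog u$ in place of $\O(u^{1-c})$.
\end{theorem}

By Theorem~\ref{thm:probe}, dense dynamic FIDs have no cell-probe trade-off between time and
redundancy above $\polylog u$ bits.
Some assumption on the density is necessary.
For $n=u^{1-c/2}$, the bound of~\cite{LLYZ23b} gives redundancy $u^{1-c/2-o(1)}$ at the optimal time.

\subsubsection{Reduction to blocks}

Let $E(m,s)=s\lg\frac ms+(m-s)\lg\frac m{m-s}$, so that
$E(m,s)-\lg(m+1)\le\lg\binom ms\le E(m,s)$.
If a string of length $m$ with $s$ ones is cut into pieces of length $m_i$ with $s_i$ ones,
then Pinsker's inequality gives
\begin{equation}\label{eq:gap}
E(m,s)-\sum_iE(m_i,s_i)\ \ge\ 2\sum_i\frac{(s_i-m_is/m)^2}{m_i}.
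\end{equation}
Both theorems follow from the next lemma.

\begin{lemma}[Block]\label{lem:block}
Let $L=\Theta(w)$, and let $N\le2^L$ be a multiple of $w^{64}$.
There is a dynamic FID for $N$ bits with the time bounds of Theorem~\ref{thm:ram},
stored in $\O(w/\log w)$ resizable arrays, such that:
\begin{enumerate}
\item With $n$ ones, the arrays hold $E(N,n)+w^{\O(1)}$ bits between operations,
plus $\O(N/w)$ bits if $n/N\notin[2\gamma/3,1-2\gamma/3]$.
\item It needs $2^{\O(L)}$ words of read-only tables and temporary memory,
which all blocks can share. The constant in this exponent is absolute.
\item The lengths of the arrays change by $\O(w/\log w)$ bits per update,
amortized and in expectation.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Take $L=\floor{c_0\lg u}$, with $c_0$ so small that the tables and the temporary memory
fit in $\sqrt u$ words.
Pad $B$ with zeros and cut it into blocks of $N=2^L$ bits.
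A fixed tree of degree $w^{1/10}$, with Fact~\ref{fact:sps} at each node,
reduces an operation to one block in $\O(\log u/\log\log u)$ time.
This tree takes $\O(uw/N)$ bits.
Fact~\ref{fact:arrays} places the arrays of all blocks in one memory,
at a cost of $\O(uw^2/\sqrt N)$ bits.

Every block takes at most $N+w^{\O(1)}$ bits,
since a block that pays the term $\O(N/w)$ has entropy $N-\Omega(N)$.
This gives the first space bound.
Now let $\gamma u\le n\le(1-\gamma)u$.
The padding adds $\O(N)$ to $E(u,n)$.
Apply~\eqref{eq:gap} to the partition into blocks.
A block that pays $\O(N/w)$ contributes $\Omega(N)$ to the right-hand side.
Hence the blocks take $E(u,n)+\O(N)+w^{\O(1)}u/N$ bits in total.
\end{proof}

\subsubsection{Techniques}

A block is a tree of degree $k=w^{1/10}$, and we may spend only constant time at each level.
Each node may waste only $2^{-\Omega(L)}$ bits.
There are three obstacles.

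\paragraph*{Reading one child.}
The encoding of a node is about $k$ words long, and we can read only $\O(1)$ of them.
As in~\cite{Yu19}, we cut the possible counts of the children into boxes on which their
distribution is almost flat.
Inside a box, most of the information can be written in plain fields.
This code covers all but a $1/w^{\Theta(1)}$ fraction of the cases.
We assign the remaining cases to the remaining codewords by exact enumeration,
and randomize the code so that they are rare on every input.

\paragraph*{Fractional growth.}
An update changes the entropy of every subtree on its path by a non-integer number of bits.
This changes a radix in the encoding of every node on the path.
We factor each radix into a \emph{hot} part and a \emph{cold} part.
The hot part depends only on a few low-order bits of the count,
so the hot parts of all $k$ children are handled by one table lookup.
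The cold part rarely changes, and an update need not know it.

\paragraph*{Memory.}
The subtrees have variable lengths and must be stored without gaps.
The nested adapters of~\cite{LLYZ23a} translate each address through all ancestors,
which is too slow for us.
Instead, we give each node a fixed address and more room than it needs.
The room that is not in use holds a small random part of the data itself,
and only this part is slow to access.
(Yu~\cite{Yu20} also confines variable-length parts to rarely queried data, in a static dictionary.)
A network of small matchings moves this part in $\O(1)$ expected time per level.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the model, the parameters and the tools.
Section~\ref{sec:memory} constructs the memory manager,
and Section~\ref{sec:nodes} constructs the encoding of a node.
Section~\ref{sec:block} combines them to prove Lemma~\ref{lem:block}.
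Section~\ref{sec:ext} proves Theorem~\ref{thm:probe},
and Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notation.}
We write $[m]=\{0,\dots,m-1\}$, $\lg=\log_2$ and $x^+=\max\{x,0\}$.
Hidden constants may depend on $\gamma$ and on the ratio $L/w$, and $w$ is sufficiently large.

\subsection{Computational model}

Arithmetic (including multiplication and division), shifts and bitwise operations
on $\O(w)$ bits take constant time.
Changing $w$ by a constant factor, we assume $w=k^{10}$ for a power of two $k$.
We use the following parameters, which we have not optimized:
\begin{gather*}
\beta=k^8,\qquad W=3L,\qquad \eta=2^{-2L},\qquad \kappa=\ceil{4L/\beta}=\Theta(k^2),\\
\tau=w^2,\qquad \eps=w^{-5},\qquad q=w^8,\qquad \delta=w^{-14},\qquad b=w^{64}.
\end{gather*}
Memory inside a block is measured in \emph{units} of $\beta$ bits.
Note that $k\beta=o(L)$.

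Every table below is indexed by $\O(L)$ bits and has entries of $w^{\O(1)}$ bits.
It can be filled in $2^{\O(L)}$ time by enumeration or dynamic programming
with exact rational arithmetic.
Tables may depend on the random choices, but not on the bit-vector.

\begin{fact}[Searchable partial sums~\cite{PD06,Bil18}]\label{fact:sps}
A sequence of $k$ non-negative $\O(w)$-bit integers can be stored in $\O(k)$ words,
so that prefix sums, searches among the prefix sums, and changes of an entry by $\pm1$
take $\O(1)$ time. The structure can be built in $\O(w)$ time.
\end{fact}

\subsection{Memory model}

Space is the length of the prefix of memory that is in use.
This is the model $\mathcal M_B$ of~\cite{RR03}.
We need three known ways of sharing memory.
The first cuts arrays into chunks of $\sqrt T$ words and keeps a directory for each array.

\begin{fact}[\cite{RR03,LLYZ23a,KLZ26}]\label{fact:arrays}
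Any $m$ resizable arrays, each of at most $T$ words, can be stored with $\O(m\sqrt T)$ extra words.
Access takes $\O(1)$ time, and adding or removing a last word takes $\O(1)$ amortized time.
\end{fact}

\begin{fact}[Adapters~\cite{LLYZ23a}]\label{fact:adapter}
For all $\ell_1,\ell_2\le T$ there is a bijection from the entries of two arrays
of lengths $\ell_1$ and $\ell_2$ onto $[\ell_1+\ell_2]$,
such that changing one length by one changes $\O(\log T)$ images.
The bijections and their differences can be tabulated in $T^{\O(1)}$ time.
\end{fact}

The third is the random-permutation rule of Berger et al.~\cite{BKPTW22}.
There are $G$ items and $G$ slots,
and each item has an independent, uniformly random ranking of the slots.
Given a set $I$ of items and a set $J$ of slots,
the items of $I$, in increasing order, each take their favorite free slot of $J$, if one is left.

\begin{lemma}[\cite{BKPTW22}]\label{lem:match}
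If $I$ or $J$ changes by one element, then $\O(\log G)$ items change their slot in expectation.
\end{lemma}
\begin{proof}
Compare the two runs, from the start if $J$ changed, and from just after the extra item if $I$ changed.
One run has a set $F$ of free slots, and the other has $F$ minus at most one slot.
This relation is preserved by each step.
An item behaves differently in the two runs only if the missing slot is its favorite in $F$,
which has probability $1/|F|$.
Since $|F|$ drops by one at each step, the sum of these probabilities is $\O(\log G)$.
\end{proof}

\section{Managing memory}\label{sec:memory}

Fix a tree of height $1\le H=\O(w/\log w)$, with all leaves at height $0$
and at most $k$ children per node.
Fix a constant $\sigma\ge1$, and let $X(v)$ be $\sigma$ plus the height of $v$.
Each node $v$ has an integer \emph{demand} $A_v$. The demands are \emph{legal} if
\[
0\le A_v\le k^{X(v)}\ \text{ for all $v$},\qquad
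o_v:=A_v-\sum_{v'\text{ child of }v}A_{v'}\ \ge0\ \text{ for all internal $v$}.
\]
A \emph{cell} holds one unit.
Each leaf has a \emph{source array} of $k^\sigma$ cells, of which the first $A_v$ are \emph{lent}.
Each internal node has a source array of $\kappa$ cells, of which the first $\min\{o_v,\kappa\}$ are lent.
The memory manager keeps nothing in the lent cells of a source array.
Its task is to store a fixed number of \emph{spare units} of arbitrary content.

\begin{lemma}\label{lem:memory}
For some $Z=\O(Hk^{H+\sigma+2})$, one can store $Z$ spare units
in $Z+A_{\mathrm{root}}$ cells, source arrays included.
The cells form $H+\sigma$ resizable arrays and a part of fixed size. Moreover:
\begin{enumerate}
\item The location of a spare unit can be computed in $\O(k^6)$ time
from the demands of $\O(1)$ nodes and their children.
\item Let the demands change to other legal demands, both independent of the random choices
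of the manager, and let $D$ be the sum of the absolute changes.
Given the demands of the changed nodes and of their parents, siblings and children,
the layout is restored in $\O(\beta D)$ expected time.
A source cell is accessed only if it becomes lent or stops being lent.
\item If $A_{\mathrm{root}}$ changes by $D'$,
then the lengths of the resizable arrays change by $\O(HD')$ cells in expectation.
\end{enumerate}
\end{lemma}

\begin{proof}
We route the demands to the root through a network that imitates addition in base $k$.

\emph{Flows.}
Choose $\xi\in[k^{H+\sigma}]$ uniformly, and round the demands at every scale $x\ge 0$:
\[
P_v(x)=k^x\left\lfloor\frac{A_v+(\xi\bmod k^x)}{k^x}\right\rfloor\ \text{ for }x<X(v),
\qquad P_v(x)=0\ \text{ for }x\ge X(v).
\]
Then $P_v(0)=A_v$ and $|P_v(x)-A_v|\le k^x$. Put $f_v(x)=P_v(x)-P_v(x+1)$.
For internal $v$, put
\[
g_v(x)=P_v(x)-\sum_{v'\text{ child of }v}P_{v'}(x),\qquad \hat g_v(x)=\min\{g_v(x),\kappa k^x\}.
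\]
These numbers are multiples of $k^x$.
They satisfy $|f_v(x)|\le2k^{x+1}$, $|g_v(x)-o_v|\le(k+1)k^x$ and $|\hat g_v(x)|\le\kappa k^x$.

An internal node $v$ has a \emph{switch} $(v,x)$ for each $0\le x<X(v)$.
A leaf has one switch, which plays the role of $(v,x)$ for all $x<\sigma$.
Switch $(v,x)$ sends the flow $f_v(x)$ to switch $x$ of the parent of $v$,
or out of the network if $v$ is the root.
For internal $v$ and $1\le x<X(v)$, switch $(v,x-1)$ sends $\hat g_v(x)$ to $(v,x)$.
Finally, the source array of $v$ sends its number of lent cells to $(v,0)$.
For internal $v$, this number is $\hat g_v(0)$.

At every switch the outflow is at least the inflow.
At a leaf, both equal $A_v$.
At an internal switch, using $g_v(X(v))=0$, the outflow minus the inflow is
\[
g_v(x)-g_v(x+1)+\hat g_v(x+1)-\hat g_v(x)
=\bigl(g_v(x)-\kappa k^x\bigr)^+-\bigl(g_v(x+1)-\kappa k^{x+1}\bigr)^+ .
\]
This is non-negative, because $g_v(x+1)-g_v(x)\le2(k+1)k^{x+1}\le\kappa(k^{x+1}-k^x)$.

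\emph{Layout.}
Replace each connection between two switches by two opposite \emph{channels},
which carry the positive and the negative part of its flow.
A channel is an array whose length is the bound on the flow stated above.
Source arrays are channels too, with no sending switch.
Every cell of a channel is the \emph{home} of one spare unit.
If a channel carries a flow $a$, then its first $a$ cells are lent to the sender,
and their spare units are handed to the receiver.
All other spare units stay at home.
A switch stores the units handed to it in the cells lent to it.
It has enough cells, by the inequality just proved.

For the flow that leaves $(\mathrm{root},x)$, we lend this switch
a resizable array of $f_{\mathrm{root}}(x)+2k^{x+1}\ge0$ cells.
We also hand it $2k^{x+1}$ further spare units, which have no home.
Since $\sum_xf_{\mathrm{root}}(x)=A_{\mathrm{root}}$,
there are exactly $A_{\mathrm{root}}$ more cells than spare units.
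A node $v$ accounts for $\O(\kappa k^{X(v)})$ spare units, which gives the bound on $Z$.

An internal switch $(v,x)$ divides its channels into runs of $k^x$ cells.
It has $G=\O(k^3)$ possible runs.
It assigns handed runs to lent runs by the rule of Lemma~\ref{lem:match},
which it can evaluate from scratch in $\O(k^6)$ time.
The switch of a leaf applies the same rule to single cells.
Its assignment depends only on $A_v$, so we tabulate it,
together with the differences between consecutive values of $A_v$.
A spare unit is either at home or in the cell that one switch assigns to it. This proves~(1).

\emph{Updates.}
Suppose that $A_v$ changes by $d$.
Over the choice of $\xi$, the number $P_v(x)$ changes with probability at most $d/k^x$,
and its expected absolute change is at most $d$. This proves~(3).
If $P_v(x)$ does not change, neither does $P_v(x+1)$,
so the affected scales are found by scanning upwards from $x=0$.
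A change of $P_v(x)$ affects $\O(1)$ flows,
at the switches of scale $x-1$ and $x$ of $v$ and its parent.
For each affected switch we compute the old and the new assignment.
We then read all runs whose location changes, and write them to their new locations.

Consider the cost caused by $v$ at scale $x$.
In expectation, $\O(d/k^x)$ assignments are computed,
and $\O(d/k^x)$ runs enter or leave the sets being matched.
By Lemma~\ref{lem:match}, each such run causes $\O(\log k)$ expected moves.
A run is contiguous, so a move takes $\O(1+\beta k^x/w)$ time.
The total is
\[
\sum_{x\le H+\sigma}\O\left(\frac d{k^x}\Bigl(k^6+\frac{\beta k^x\log k}w\Bigr)\right)
=\O\left(dk^6+d\beta\,\frac{H\log k}w\right)=\O(\beta d).
\]
The switch of a leaf adds $\O(d\log w)$ expected time. Summing over $v$ proves~(2).
\end{proof}

\section{Encoding the nodes}\label{sec:nodes}

We use the spill-over representation of~\cite{Pat08}.
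Given its count of ones, a subtree is represented by a whole number of units
and one integer of $\O(L)$ bits, its \emph{spill}.
The count and the spill are stored by the parent.

\subsection{Leaves}

A leaf holds $b$ bits of the vector.
We use the tree of~\cite{LLYZ23a}, and include the proof because we need the exact size of its spill.
Let $M^\circ(m,s)=\floor{(\lg\binom ms-W)/\beta}^+$.

\begin{lemma}[Based on~\cite{LLYZ23a}]\label{lem:leaf}
Given $s$, a string of $b$ bits with $s$ ones can be represented by an array of $M^\circ(b,s)$ units
and a spill with at most $(1+\eta)^{2b-1}\binom bs2^{-\beta M^\circ(b,s)}$ possible values.
Queries and updates take $\O(k^2\log^4w)$ time.
\end{lemma}
\begin{proof}
We prove the size bound for every power of two $m\le b$ in place of $b$.
The case $m=1$ is trivial.
Let the two halves of the string have counts $s'$ and $s''$, and spill ranges $K'$ and $K''$.
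Then $t=M^\circ(m,s)-M^\circ(m/2,s')-M^\circ(m/2,s'')$ is non-negative.
Combine the two spills into an integer below $K'K''$,
and write its low $\beta t$ bits in $t$ units owned by the node.
The quotient has $\ceil{K'K''/2^{\beta t}}$ possible values.
Reserve an interval of this many spill values for each $s'$.

Let $R=\binom ms2^{-\beta M^\circ(m,s)}$.
By induction and Vandermonde's identity, the intervals have total length at most
$(1+\eta)^{2m-2}R$ before rounding.
If $M^\circ(m,s)=0$, there is no rounding.
Otherwise $R\ge2^W$, and rounding adds at most $m+1\le\eta R$.

The array of a node joins its own units and the arrays of its children by two adapters.
Spills have $\O(w)$ bits, so only the first $\O(k^2)$ own units matter.
We decode a node by a binary search over its intervals,
and translate an address in $\O(\log b)$ time.
An update changes each $M^\circ$ on its path by at most one, as $\lg b<\beta$.
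So $\O(\log b)$ own units are added or removed, which we do one at a time.
Each of them makes $\O(\log b)$ adapters move $\O(\log b)$ units.
We then encode the path again.
\end{proof}

\subsection{Hot and cold digits}

Fix a \emph{reference density} $p\in[\gamma/2,1-\gamma/2]$ that is a multiple of $1/b$,
and let $\theta=\lg\frac{1-p}p=\O(1)$.
We build the tables of this section for every such $p$.
Choose $\rho\in[q]$ and $\varphi\in[\beta]$ uniformly and independently.
Split every count $s$ into its \emph{low part} and its \emph{coarse part},
\[
\lambda(s)=(s+\rho)\bmod q,\qquad \bar s=s-\lambda(s).
\]
A change of $s$ by one \emph{wraps} if it changes $\bar s$. This has probability $1/q$.

A node of height $j$ covers $m=bk^j$ bits.
Its count $s$ is \emph{in range} if $|s/m-p|\le\delta$.
We make the following definitions whenever $|s/m-p|\le2\delta$.
Define integers $e,e'$ and reals $r,r'\in[0,\beta)$ by
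\[
\theta\lambda(s)+\varphi=\beta e+r,\qquad
\lg\binom m{\bar s}-\varphi-W-2\lg(1/\eps)=\beta e'+r',
\]
and let
\begin{align*}
M(m,s)&=e+e', & K(m,s)&=\Bigl\lfloor(1+\eta)^{2m-1}\tbinom ms2^{-\beta M(m,s)}\Bigr\rfloor,\\
a(s)&=\floor{2^r/\eps}, & a'(m,s)&=\floor{(1-2\eps)2^{r'}/\eps}.
\end{align*}
The subtree will be charged $M(m,s)$ units, and its spill will lie in $[K(m,s)]$.
The \emph{hot radix} $a$ depends only on $\lambda(s)$.
The \emph{cold radix} $a'$ depends only on $m$ and $\bar s$.

Between $\bar s$ and $s$, the ratio of consecutive binomial coefficients is $2^\theta(1\pm\O(\delta))$.
Since $\delta q=o(\eps)$, we get $\binom ms=\binom m{\bar s}2^{\theta\lambda(s)}(1\pm\eps)$.
Also $(1+\eta)^{2m}=1+o(\eps)$, because $m\le2^L$. Therefore
\begin{gather}
a\,a'\,2^W\ \le\ K(m,s)\ \le\ (1+\O(\eps))\,a\,a'\,2^W,\label{eq:K}\\
0\ \le\ \lg\tbinom ms-W-\beta M(m,s)\ <\ 3\beta.\label{eq:M}
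\end{gather}
A spill \emph{overflows} if it is at least $aa'2^W$.
Any other spill is read as a triple:
a \emph{hot digit} in $[a]$, a \emph{cold digit} in $[a']$, and $W$ \emph{plain bits}.

To bring a leaf into this format, note that $M^\circ(b,s)-M(b,s)\in\{0,1,2\}$ by~\eqref{eq:M}.
Move this many units from the end of its array into its spill.
By Lemma~\ref{lem:leaf}, the result is below $K(b,s)$.
Then add a uniformly random tabulated shift modulo $K(b,s)$.
By~\eqref{eq:K}, the spill of a leaf overflows with probability $\O(\eps)$.

\subsection{Headers}

Fix a height $j\ge1$ and a count $s$ in range.
Let $m=bk^j$ and $m'=m/k$.
Let $\Delta$ be the largest power of two that is at most $\sqrt{m'}/w^8$, so that $\Delta\ge kq$.
Consider a vector $(s_1,\dots,s_k)$ of counts of the children, with sum $s$.
Each $\bar s_i+\rho$ is a multiple of $q$, so for $1\le i<k$ we can write
\[
\bar s_1+\dots+\bar s_i+i\rho=\Delta t_i+q\mu_i,\qquad \mu_i\in[\Delta/q].
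\]
The \emph{header} of the vector is the list of pairs $(t_i,\lambda(s_i))$ for $i<k$.
It also determines $\lambda(s_k)$.
Integer vectors with sum $s$ correspond bijectively to pairs of a header and a list $(\mu_i)$.
The $(\Delta/q)^{k-1}$ vectors with a given header form its \emph{box}.
A header and the vectors in its box are \emph{typical} if
\[
|\Delta t_i-i\bar s/k|\le\tau\sqrt{m'}\qquad\text{for all }i<k .
\]
This condition involves only coarse parts.
There are $w^{\O(k)}$ typical headers.

The left-hand side differs from $|s_1+\dots+s_i-is/k|$ by at most $3\Delta$.
So in a typical vector, every prefix sum is within $2\tau\sqrt{m'}$ of $is/k$,
and in particular $|s_i/m'-p|\le2\delta$.
In an atypical vector, some prefix sum is off by at least $\tau\sqrt{m'}/2$.
In that case, \eqref{eq:gap} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:atypical}
E(m,s)-\sum_iE(m',s_i)\ \ge\ \tau^2/(2k).
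\end{equation}

The node will have $\ell=(k-1)(W+\lg(\Delta/q))$ bits of plain fields.
Let $d_j=\floor{(\ell-L)/\beta}$, and define the \emph{excess} of a typical vector by
\[
o=M(m,s)-\sum_iM(m',s_i)-d_j .
\]

\begin{lemma}\label{lem:box}
Within a typical box, the product $\Pi=\prod_i\binom{m'}{s_i}$ varies by a factor of $1+\O(\eps)$.
The excess of a typical vector satisfies $0\le\beta o\le w^5$.
\end{lemma}
\begin{proof}
While all counts are within $\O(\tau\sqrt{m'})$ of $s/k$,
moving a one from one child to another multiplies $\Pi$ by $1\pm\O(\tau/\sqrt{m'})$.
Two vectors of a box are $\O(k\Delta)$ such steps apart, and $k\Delta\tau/\sqrt{m'}\le\eps$.
This proves the first claim.
By~\eqref{eq:M},
\[
\beta o=\lg\frac{\binom ms}{\Pi\cdot(\Delta/q)^{k-1}}+L\pm\O(k\beta).
\]
By the first claim and Vandermonde's identity, the denominator is at most $2\binom ms$.
Hence $o\ge0$.
For the upper bound, $\binom ms$ is at most $(m+1)^k$ times the product of the most balanced vector,
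which is $\O(k\tau\sqrt{m'})$ steps away.
Hence $\beta o=\O(kL+k\tau^2)\le w^5$.
\end{proof}

\subsection{Fast and slow codewords}

A \emph{configuration} of the node consists of
\begin{itemize}
\item a typical vector $(s_i)$ with sum $s$, and spills $z_i\in[K(m',s_i)]$ of the children;
\item a \emph{cargo} of $(\kappa-o)^+$ units, where $o$ is the excess of the vector;
\item a \emph{tag} of two units.
\end{itemize}
The cargo and the tag will be spare units.
The cargo fills the room that the counts and spills leave free,
so that the node can be stored in a fixed length.
A \emph{codeword} consists of a spill in $[K(m,s)]$ and a \emph{record} of $d_j+\kappa+2$ units.

\begin{lemma}\label{lem:node}
There is a randomized injection from configurations to codewords,
which can be computed and inverted in $\O(w^2)$ time.
It classifies each configuration as \emph{fast} or \emph{slow}, and has the following properties.
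\begin{enumerate}
\item In a fast configuration, the spills of the node and of its children do not overflow.
\item Suppose that the spill of the node does not overflow,
and that we know $s$, its hot digit and its plain bits.
In $\O(1)$ time we can tell from the record whether the configuration is fast.
If it is, then for any $i$ we obtain $s_1+\dots+s_i$ and the hot digit and plain bits of $z_i$
in $\O(1)$ time.
We obtain the whole configuration, except for the tag, in $\O(k)$ time.
\item In the setting of (2), let a fast configuration change as follows.
One count $s_i$ and the sum $s$ change by one without wrapping, $s$ stays in range,
and $z_i$ and the cargo are replaced.
In $\O(k)$ time we either report that the new configuration is slow,
or compute its record, hot digit and plain bits.
In the latter case the cold digit of the node is unchanged.
The time is $\O(1)$ if $M(m,s)$, $M(m',s_i)$, the cargo and the cold digit of $z_i$ are all unchanged.
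\item A fixed configuration in which no $z_i$ overflows is slow with probability at most $2k^2\eps$.
Conditioned on a fixed configuration being slow,
its spill overflows with probability $\O(1/k^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a,a',K$ for the parameters of the node, and $a_i,a_i',K_i$ for those of child $i$.
A record has $\ell+\ell'$ bits, where $3L\le\ell'\le3L+3\beta$.
The number of codewords is $Q=K2^{\ell+\ell'}$.

\emph{The cold number.}
Suppose that no $z_i$ overflows.
Combine the cold digits of the children into an integer below $R=\prod_ia_i'$.
Add a uniformly random shift modulo $R$, taken from a table indexed by $R$.
Append the cargo as the low-order bits, and call the result $y$.
For a fixed vector, $y$ ranges over $[\max\{Y,R\}]$, where $Y=R\,2^{\beta(\kappa-o)}$.
By~\eqref{eq:K} and the definition of $o$,
\[
Y\cdot2^{kW}\prod_ia_i=(1\pm\O(k\eps))\cdot\Pi\cdot2^{\beta(\kappa+d_j-M(m,s))}.
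\]
The hot radices are determined by the header.
So, by Lemma~\ref{lem:box}, $Y$ varies by a factor of $1+\O(k\eps)$ within a box,
although $R$ and $o$ separately vary much more.

Let $\Gamma=(2^\beta/\eps)^k=2^{o(L)}$, which is an upper bound on $R$.
Call a typical header \emph{heavy} if $Y\ge\Gamma$ throughout its box, and \emph{light} otherwise.
For a heavy header, $o\le\kappa$ holds throughout the box,
and we let $Y^*$ be the minimum of $Y$ on the box.
For a light header we let $Y^*=2\Gamma$, so that $y<Y^*$ always holds.

\emph{Fast configurations.}
Let $f\in[2^{2\beta}]$ be the tag XORed with a uniformly random mask,
and let $F=\floor{(1-k^2\eps)2^{2\beta}/a'}$.
A configuration is fast if no $z_i$ overflows, $y<Y^*$ and $f<a'F$.

A \emph{summary} consists of a typical header, a hot digit for each child,
a number in $[Y^*]$ and a number in $[F]$.
A fast configuration is described by the tuple made of
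\begin{itemize}
\item its summary, in which the last two numbers are $y$ and $\floor{f/a'}$;
\item the residue $f\bmod a'$;
\item the numbers $\mu_i$ and the plain bits of all children, which take $\ell+W$ bits.
\end{itemize}
Distinct fast configurations have distinct tuples.
By the choice of $Y^*$, every tuple with a heavy header comes from a fast configuration.

\emph{Counting.}
By Vandermonde's identity, the number of configurations with a heavy header is at most
\[
\sum_{(s_i)\text{ typical}}2^{\beta(\kappa-o+2)}\prod_iK_i
\ \le\ (1+\eta)^{2m-k}\binom ms2^{-\beta M(m,s)}\,2^{\ell+\ell'}\ \le\ (1-\eta)Q .
\]
The last step uses $k\ge4$ and $K\ge2^W$.
For a light header we have $K_i\le2a_ia_i'2^W$, $\prod_i a_i\le\Gamma$ and $\max\{Y,R\}\le2\Gamma$.
So the number of configurations with a light header, and the number of tuples with a light header,
are each at most $2^{\ell+W+o(L)}\le\eta Q/2$.

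Let $T$ be the number of all tuples, and $T_h$ the number of those with a heavy header.
There are at most $(1-\eta/2)Q$ configurations, and at least $T_h\ge T-\eta Q/2$ of them are fast. Hence
\begin{equation}\label{eq:slow}
\text{the number of slow configurations is at most }Q-T .
\end{equation}
The condition on $f$ excludes at least a $k^2\eps$ fraction of the configurations with a heavy header. Hence
\begin{equation}\label{eq:T}
T\le(1-k^2\eps+\eta)Q .
\end{equation}
By~\eqref{eq:K} and~\eqref{eq:T}, $T\le aa'2^{W+\ell+\ell'}$.
Since $T$ equals $a'2^{\ell+W}$ times the number of summaries,
there are at most $a2^{\ell'}$ summaries.

\emph{The code.}
Number the summaries consecutively from zero.
To encode a fast configuration, split the number of its summary into the hot digit of the node
and $\ell'$ bits of the record.
The cold digit of the node is $f\bmod a'$, and its plain bits are those of the first child.
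The other $\ell$ bits of the record hold the $\mu_i$ and the plain bits of the other children,
in fixed fields.

Call a codeword \emph{reserved} if its spill does not overflow
and its hot digit and $\ell'$-bit field form the number of a summary.
There are exactly $T$ reserved codewords.
To encode a slow configuration, compute its rank among the slow configurations,
add an independent uniformly random tabulated shift modulo $Q-T$,
and take the unreserved codeword of that rank.
By~\eqref{eq:slow}, the whole map is injective.

The unreserved codewords form two products of integer ranges,
so they are ranked and unranked by arithmetic on $\O(k)$ words.
To rank a slow configuration, write it as $k+1$ symbols of $\O(L)$ bits:
the pairs $(s_i,z_i)$, followed by the cargo and the tag.
Slow configurations are recognized by an automaton with $\O(L)$ bits of state.
It keeps the running sums of $s_i$, $\bar s_i$ and $M(m',s_i)$,
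the header so far, the cold digits and radices so far, and an overflow flag.
For each state and symbol, we tabulate the number of accepted continuations
that start with a smaller symbol.
Ranking adds $k+1$ table entries, and unranking makes $k+1$ binary searches.
Both take $\O(k^2L)=\O(w^2)$ time.

\emph{Properties.}
Property (1) holds by construction.
For (2), the configuration is fast exactly when its codeword is reserved.
The number of a summary has $\O(L)$ bits.
So a table indexed by this number, $s$ and $i$ returns $t_i$,
the sum $\lambda(s_1)+\dots+\lambda(s_i)$ and the hot digit of $z_i$.
The number $\mu_i$ and the plain bits of $z_i$ are read directly.
In $\O(k)$ time we find all counts, hence $R$ and $o$, and we unpack $y$.

For (3), no coarse part changes.
So the $t_i$, the $\mu_i$, all cold radices, $f$ and $F$ are unchanged,
and so is the cold digit $f\bmod a'$.
In $\O(k)$ time we compute the new $y$ and look up the new summary, if it exists.
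Under the additional assumptions, $y$ is unchanged too.
The new summary then differs from the old one only in $\lambda(s_i)$ and the hot digit of $z_i$.
One table lookup finds its number or reports that $y\ge Y^*$,
and only $\O(1)$ fields of the record change.

For (4), the mask gives $\Pr[f\ge a'F]\le k^2\eps+a'/2^{2\beta}$.
For a heavy header, the shift modulo $R$ gives $\Pr[y\ge Y^*]\le(Y-Y^*)/Y+1/R=\O(k\eps)$.
The sum is at most $2k^2\eps$.
A slow configuration receives a uniformly random unreserved codeword.
By~\eqref{eq:T} there are at least $(k^2\eps-\eta)Q$ of these,
and by~\eqref{eq:K} only $\O(\eps)Q$ codewords overflow.
\end{proof}

We use independent masks and shifts for different heights,
and call them the \emph{coding randomness}.

\begin{corollary}\label{cor:slow}
Encode a complete subtree bottom-up,
where the bit-vector, the cargos and the tags do not depend on the coding randomness.
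Then each internal node is slow with probability at most $3k^2\eps\le w^{-4}$.
\end{corollary}
\begin{proof}
Use induction on the height.
The spill of a child overflows with probability $\O(\eps)$.
For a leaf this was shown above, and for an internal child the probability is at most
$3k^2\eps\cdot\O(1/k^2)$.
The configuration of a node is independent of the coding randomness of its own height.
So the node is slow with probability at most $2k^2\eps+\O(k\eps)$.
\end{proof}

\section{The FID of a block}\label{sec:block}

We now prove Lemma~\ref{lem:block}.
Cut the block into $N/b$ leaves, and build a left-aligned tree of degree $k$ and height
$H=\max\{1,\ceil{\log_k(N/b)}\}=\O(w/\log w)$ over them.
A node of height $j$ is \emph{complete} if it has $k^j$ leaves.
At most $H$ nodes are incomplete.

\subsection{Layout}

\paragraph*{Clean and explicit nodes.}
After every $\delta N/8$ updates, a \emph{sweep} sets $p$ to the density of the block,
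rounded down to a multiple of $1/b$.
If $p\notin[\gamma/2,1-\gamma/2]$, the block is \emph{extreme} until the next sweep,
and all its leaves are \emph{explicit}.
Otherwise, a leaf with count $s$ becomes \emph{clean} as soon as $|s-pb|\le\delta b/2$.
It becomes explicit just before an update would make $|s-pb|>\delta b$.

An internal node is clean if it is complete, its children are clean,
and the vector of their counts is typical. Otherwise it is explicit.
The count of a clean node is in range.
Which nodes are clean depends only on the operations and on $\rho$.

\paragraph*{Leaves.}
A \emph{page} has $\sqrt b$ units.
Let $h$ be the largest integer such that $h\sqrt b\le M(b,s)$ for all $s$ in range.
A clean leaf $v$ keeps its first $h\sqrt b$ units in $h$ pages.
Its demand is $A_v=M(b,s)-h\sqrt b$, and it keeps the next $A_v$ units in its lent source cells.
By~\eqref{eq:M}, $A_v\le S$ for some $S=\Theta(\delta b/\beta)$.
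An explicit leaf has demand zero, and keeps the whole array of Lemma~\ref{lem:leaf} in pages.
It adds a page when it runs out of room, and frees one when two are empty.

\paragraph*{Internal nodes.}
Every internal node of height $j$ has a record of $d_j+\kappa+2$ units at a fixed address.
The record includes its source array and two additional spare units.

For a clean node, $o_v$ is the excess of its vector.
The cells of its source array that are not lent form the cargo,
and the two additional spare units form the tag.
The record is that of Lemma~\ref{lem:node}.
By telescoping, $A_v$ equals $M(m,s)$ minus a number that depends only on $h$ and the height.
So the demand of a clean node is known from its count.

For an explicit node, $o_v=0$, and the record holds the $\kappa+2$ spare units verbatim.
An explicit node also has a \emph{descriptor} of $\O(k)$ words.
It holds the structures of Fact~\ref{fact:sps} for the ones and the zeros of the children.
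For each child, it also holds the demand, and either the spill or a pointer to a descriptor.
Descriptors are kept contiguous, with the help of parent pointers.
The same data for the root, along with $p$ and $h$, takes $\O(1)$ words.

By Lemma~\ref{lem:box}, a node of height $j$ has demand at most $2Sk^j$.
So the demands are legal if $\sigma$ is the least integer with $k^\sigma\ge2S$.
We apply Lemma~\ref{lem:memory}. Including the tags, the number of spare units is
\[
Z'=\O(Hk^{H+\sigma+2})=\O(w^2\delta N/\beta).
\]
A spare unit can be read or written in $\O(w^3)$ time.
We decode $\O(1)$ paths from the root to find its location.
If we write into a cargo or a tag, we encode the path again.

\paragraph*{Pages.}
Page $t$ of leaf $i$ has the name $tN/b+i$, counting both from zero.
If there are $P$ pages, they occupy the slots $0,\dots,P-1$ of an array, the \emph{page area}.
A page whose name is below $P$ is in the slot with that number.
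The other pages are \emph{displaced}, and fill the remaining slots.
Hash tables with $\O(1)$ words per entry map displaced pages to their slots and back.
Adding or removing a page moves $\O(1)$ pages.

There are $\O(\sqrt b)$ displaced pages per explicit leaf.
Indeed, if $P\ge hN/b$, then every displaced page has $t\ge h$, and so belongs to an explicit leaf.
If $P<hN/b$, then every displaced page fills the slot of a missing name with $t<h$,
and that name belongs to an explicit leaf.

\paragraph*{Using the spare units.}
Pad the page area, if necessary, to at least $V=\floor{N/(w\beta)}$ units.
Choose a uniformly random cyclic interval of $Z'$ positions in $[V]$.
These positions are stored in the spare units.
The other positions are stored consecutively in an ordinary array.
The positions that we access do not depend on the interval, and $Z'/V=\O(w^{-11})$.
So a unit of the page area is accessed in $\O(1)$ expected time.

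The contents of the page area do not depend on the coding randomness.
Hence Corollary~\ref{cor:slow} applies to every clean node at every moment.

\subsection{Operations}

\paragraph*{Queries.}
We descend from the root.
An explicit node takes $\O(1)$ time by Fact~\ref{fact:sps}.
At a fast node we use Lemma~\ref{lem:node}(2),
and pass down the count, hot digit and plain bits of the child.
For \RANK, the child is determined by the position.
For $\SELECT_1(r)$, recall that the $i$-th prefix sum is within $2\tau\sqrt{m'}$ of $is/k$,
and that $s/k=\Omega(m')$.
So only $\O(1)$ children near $rk/s$ need to be tested.
The same holds for $\SELECT_0$.

At height $1$ we spend $\O(k)$ time to obtain the whole spill of the leaf,
and we finish with Lemma~\ref{lem:leaf}.
If we meet a slow node, we decode the entire path in $\O(w^3)$ time instead.
This has probability at most $Hw^{-4}$.
The expected time is $\O(H+k^2\log^4w)=\O(w/\log w)$.

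\paragraph*{Updates.}
An update that changes a bit proceeds in four steps.
\begin{enumerate}
\item Descend as in a query, and update the leaf by Lemma~\ref{lem:leaf}.
The last $\O(\log b)$ units of its array are held in temporary memory until step~(3) ends.
\item Descend again, since writes to spare units in step~(1) may have changed some codewords.
Compute the new counts and demands on the path.
Decode, in $\O(k)$ time each, the clean node of height $1$
and every clean node at which its own demand or that of its child changes.
\item Apply Lemma~\ref{lem:memory}(2).
It accesses cargos only at nodes decoded in step~(2), and we serve it from the decoded copies.
Then store the last units of the leaf.
\item Compute the new codewords bottom-up by Lemma~\ref{lem:node}(3).
Only then overwrite the old records, and update the descriptors on the path.
\end{enumerate}
If a count on the path wraps, or if a node on the path is slow before or after the update,
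we decode and encode the entire path in $\O(w^3)$ time.
This is possible at any point, because the old records are still in place.
Internal nodes can change between clean and explicit only at a wrap.
We then create or remove their descriptors, and include the effect on the demands in step~(2).

Fix $\rho$, and suppose that no count wraps.
The demand of a clean node changes only if its number $e$ does, and then by one.
Over the choice of $\varphi$, this has probability $\O(1/\beta)$.
The demands of the explicit nodes on the path change together with that of the highest clean one.
So the expected total change of the demands is $\O(H/\beta)$.
By Lemma~\ref{lem:memory}(2), step~(3) takes $\O(H)$ expected time.
Suppose also that the path is fast before and after the update.
Then the cold digit of every internal node on it is unchanged.
Hence every node that was not decoded in step~(2) takes $\O(1)$ time in step~(4).
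The decoded nodes take $\O(k+Hk/\beta)$ expected time in total.

A slow node occurs with probability $\O(Hw^{-4})$ and adds $\O(w^3)$ time.
A wrap occurs with probability $\O(H/q)$.
By Lemma~\ref{lem:box}, it changes each demand on the path by $\O(Hw^5/\beta)$,
so it costs $\O(H^2w^5)=\O(w^7)$ expected time.
Both cases add $\O(1)$ to the expectation.

\paragraph*{Conversions and sweeps.}
To convert a leaf between clean and explicit,
we copy $\O(S)$ units between its source array and its last pages, through temporary memory.
We also decode and encode its path, and apply Lemma~\ref{lem:memory}(2).
Its first $h$ pages keep their contents.
Each demand on the path changes by $\O(S)$,
so a conversion takes $\O(H\beta S)=\O(H\delta b)$ expected time.

A sweep makes all leaves explicit, resets $p$ and $h$, and then converts the leaves that qualify.
This takes $\O(H\delta N)$ expected time, which is $\O(H)$ per update.
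We also charge to the sweep the first later conversion of each leaf.
Any further conversion follows $\Omega(\delta b)$ updates to that leaf,
so it too costs $\O(H)$ per update.
Finally, adding and freeing the pages of explicit leaves takes $\O(1)$ expected amortized time.
A sweep temporarily needs $\O(N)$ extra bits, which we count as temporary memory.
This proves the time bounds and part~(2) of Lemma~\ref{lem:block}.

For part~(3), the same estimates show that $A_{\mathrm{root}}$ changes by $\O(1/\beta)$ units per update,
amortized and in expectation.
By Lemma~\ref{lem:memory}(3), the arrays of the manager change by $\O(H)$ bits.
An update changes $\lg\binom bs$ by at most $\lg b$,
so the page area changes by $\O(\log w)$ amortized bits.
The descriptors and the hash tables change size only at wraps, conversions and page allocations,
by $\O(1)$ bits per update in the same sense.

\subsection{Space}

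The \emph{frontier} consists of the maximal clean nodes and the explicit leaves.
It partitions the block.
Write $m_v$ and $s_v$ for the length and the count of a node $v$.
Suppose first that the page area needs no padding.

The cells provided for the spare units are offset exactly by the $Z'$ positions
removed from the page area.
What remains is $d_j$ units for each internal node of height $j$,
the $A_{\mathrm{root}}$ extra cells of the manager, the pages, the descriptors and the hash tables.
Now $A_{\mathrm{root}}$ is the sum of the demands of the maximal clean nodes.
For such a node $v$, its demand, its pages and the terms $d_j$ in its subtree
add up to exactly $M(m_v,s_v)$ units.
By~\eqref{eq:M}, this is at most $E(m_v,s_v)$ bits.
The array of an explicit leaf also has at most $E(m_v,s_v)$ bits.

Everything else is overhead.
An explicit leaf causes $\O(w\sqrt b)=\O(w^{33})$ bits of unused page space and hash table entries.
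An explicit internal node causes $\O(kw)$ bits.
Let $n_1$ be the number of explicit leaves.
Let $n_2$ be the number of complete nodes with clean children and an atypical vector.
Every explicit node is incomplete, or is one of these $n_1+n_2$ nodes, or is an ancestor of one.
So the total space is at most
\begin{equation}\label{eq:space}
\sum_{v\in\text{frontier}}E(m_v,s_v)+\O(n_1w^{33}+n_2Hkw+Hkw)\text{ bits}.
\end{equation}

Let $G=E(N,n)-\sum_{v\in\text{frontier}}E(m_v,s_v)\ge0$, and suppose that the block is not extreme.
The density $n/N$ is within $\delta/8+1/b$ of $p$.
So the count of an explicit leaf differs from $bn/N$ by at least $\delta b/4$,
and~\eqref{eq:gap} gives
\[
G\ge n_1\delta^2b/8=n_1w^{36}/8 .
\]
By telescoping, $G$ is also the sum, over the explicit internal nodes,
of the left-hand side of~\eqref{eq:gap} for the partition into their children.
So~\eqref{eq:atypical} gives $G\ge n_2w^4/(2k)$.
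Since $Hkw=o(w^4/k)$, half of $G$ pays for each of the first two overhead terms in~\eqref{eq:space}.
The space is $E(N,n)+w^{\O(1)}$ bits.

If the block is extreme, then $n/N\notin[2\gamma/3,1-2\gamma/3]$,
and the overhead in~\eqref{eq:space} is $\O(Nw^{33}/b)=\O(N/w)$ bits.
Finally, suppose that the page area needs padding.
Then it has $\O(N/w)$ bits, and so do all other parts together.
If $n/N\in[2\gamma/3,1-2\gamma/3]$, this is less than $E(N,n)$;
otherwise it is covered by the term $\O(N/w)$.
This proves part~(1) and completes the proof of Lemma~\ref{lem:block}.\qed

\section{Extension to the cell-probe model}\label{sec:ext}

In the cell-probe model, only accesses to the stored data are charged.
Tables and public random bits take no space, and space is measured between operations.
We can therefore use a single block.

\begin{proof}[Proof of Theorem~\ref{thm:probe}]
Pad $B$ to a length $N<u+b$ that is a multiple of $b$,
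and apply Lemma~\ref{lem:block} with $L=\ceil{\lg N}$.
The arrays hold at most $u+w^{\O(1)}$ bits,
and at most $\lg\binom un+w^{\O(1)}$ bits if $\gamma u\le n\le(1-\gamma)u$.
It remains to store them without the loss in Fact~\ref{fact:arrays}.

An array acquires a word when it runs out of room, and releases one when two are empty.
By Lemma~\ref{lem:block}(3), $\O(1/\log w)$ words are acquired or released per update,
amortized and in expectation.
We keep the $\O(w/\log w)$ lengths at the start of memory, and every operation reads them all.
If the arrays have $T$ words in total, we assign these words to the next $T$ addresses
by the rule of Lemma~\ref{lem:match}, with fresh random rankings and $G=u^{\O(1)}$.
The assignment is determined by the lengths, so an access costs one probe.
Acquiring or releasing a word costs $\O(w)$ expected probes.
This adds $\O(w/\log w)$ probes per update.
\end{proof}

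\section{Conclusion and open problems}\label{sec:open}

At constant density, the optimal time for a dynamic FID is compatible with redundancy $\O(u^{1-c})$
in the Word-RAM model, and with redundancy $\polylog u$ in the cell-probe model.
Together with~\cite{LLYZ23b}, this separates dense bit-vectors from polynomially sparse ones.
Several questions remain.

\paragraph*{The threshold density.}
Our update time grows with $|\theta|$, the number of bits of entropy that an update adds or removes.
At which density between $\Theta(1)$ and $u^{-\Theta(1)}$ does the optimal time
start to force redundancy $n^{1-o(1)}$?

\paragraph*{Tables and randomness.}
The gap between our two theorems comes from lookup tables and temporary memory.
Can the Word-RAM redundancy be reduced to $u^{\alpha}$ for every $\alpha>0$?
Can the bounds be made deterministic and worst-case, like those of~\cite{Dom26a,Dom26b}?

\paragraph*{Insertions and deletions.}
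Our tree has a fixed shape, so we do not support updates that change the length of the bit-vector.
We do not know whether a polynomial saving is possible in optimal time for that problem.

\begin{thebibliography}{99}

\bibitem{BKPTW22}
A.~Berger, W.~Kuszmaul, A.~Polak, J.~Tidor, and N.~Wein.
Memoryless worker-task assignment with polylogarithmic switching cost.
In \emph{ICALP}, 2022. arXiv:2008.10709.

\bibitem{Bil18}
P.~Bille, A.~R. Christiansen, P.~H. Cording, I.~L. G{\o}rtz, F.~R. Skjoldjensen, H.~W. Vildh{\o}j, and S.~Vind.
Dynamic relative compression, dynamic partial sums, and substring concatenation.
\emph{Algorithmica}, 80(11), 2018.

\bibitem{DAm26}
I.~D'Ambrosio.
Always-correct succinct dynamic fusion nodes are impossible:
a cell-probe lower bound in the small-set, large-universe regime.
arXiv:2609.27945, 2026.

\bibitem{Dom26a}
G.~M. Domingues.
Compressing dynamic fully indexable dictionaries in Word-RAM.
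arXiv:2603.23119, 2026.

\bibitem{Dom26b}
G.~M. Domingues.
Achieving optimal redundancy for small dynamic rank/select dictionaries.
arXiv:2610.01853, 2026.

\bibitem{FS89}
M.~L. Fredman and M.~E. Saks.
The cell probe complexity of dynamic data structures.
In \emph{STOC}, 1989.

\bibitem{KLZ26}
W.~Kuszmaul, J.~Liang, and R.~Zhou.
Succinct dynamic rank/select: bypassing the tree-structure bottleneck.
In \emph{SODA}, 2026. arXiv:2510.19175.

\bibitem{LLYZ23a}
T.~Li, J.~Liang, H.~Yu, and R.~Zhou.
Dynamic ``succincter''.
In \emph{FOCS}, 2023. arXiv:2309.12950.

\bibitem{LLYZ23b}
T.~Li, J.~Liang, H.~Yu, and R.~Zhou.
Tight cell-probe lower bounds for dynamic succinct dictionaries.
In \emph{FOCS}, 2023. arXiv:2306.02253.

\bibitem{NS14}
G.~Navarro and K.~Sadakane.
Fully functional static and dynamic succinct trees.
\emph{ACM Transactions on Algorithms}, 10(3), 2014.

\bibitem{Pat08}
M.~P\u{a}tra\c{s}cu.
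Succincter.
In \emph{FOCS}, 2008.

\bibitem{PD06}
M.~P\u{a}tra\c{s}cu and E.~D. Demaine.
Logarithmic lower bounds in the cell-probe model.
\emph{SIAM Journal on Computing}, 35(4), 2006.

\bibitem{PV10}
M.~P\u{a}tra\c{s}cu and E.~Viola.
Cell-probe lower bounds for succinct partial sums.
In \emph{SODA}, 2010.

\bibitem{RRR01}
R.~Raman, V.~Raman, and S.~S. Rao.
Succinct dynamic data structures.
In \emph{WADS}, 2001.

\bibitem{RRR07}
R.~Raman, V.~Raman, and S.~R. Satti.
Succinct indexable dictionaries with applications to encoding $k$-ary trees, prefix sums and multisets.
\emph{ACM Transactions on Algorithms}, 3(4), 2007.

\bibitem{RR03}
R.~Raman and S.~S. Rao.
Succinct dynamic dictionaries and trees.
In \emph{ICALP}, 2003.

\bibitem{Yu19}
H.~Yu.
Optimal succinct rank data structure via approximate nonnegative tensor decomposition.
In \emph{STOC}, 2019.

\bibitem{Yu20}
H.~Yu.
Nearly optimal static Las Vegas succinct dictionary.
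In \emph{STOC}, 2020.

\end{thebibliography}

\end{document}
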